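# The conductivity exponent of planar percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the effective conductivity of site percolation on the triangular lattice vanishes as a power law at the threshold: $\sigma(p)=(p-\frac12)^{t+o(1)}$. Here $t=\frac43\zeta$, where $\zeta$ is the resistance exponent of critical percolation, and we show that $t>1$. We also prove the Efros–Shklovskii–Straley scaling law for two-phase mixtures at the level of exponents, determine the exponent of the homogenization length of the critical mixture, and determine the near-critical exponent of the chemical distance.

## 1. Introduction

We write the triangular lattice in lattice coordinates, as $\mathbb Z^2$ with steps $\pm(1,0),\pm(0,1),\pm(1,-1)$. Let $|x|=\max(|x_1|,|x_2|)$ and $\Lambda_n=[0,n)^2$. Sites are open independently with probability $p$. Given $h\in[0,1]$, put $a_x=1$ if $x$ is open, $a_x=h$ if $x$ is closed, and $a_{xy}=\min(a_x,a_y)$. The homogenized conductivity is

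$$\sigma(p,h)=\tfrac14\inf_f\ \mathbb E_p\sum_{y\sim0}a_{0y}\big(y_1+f(\theta_y\omega)-f(\omega)\big)^2, \tag{1.1}$$

where $\theta_y$ is the shift and $f$ ranges over functions of finitely many sites. Write $\sigma(p)=\sigma(p,0)$.

A power law for $\sigma(p)$ near the threshold has been predicted since the early 1970s [LT, Ki]. Mourrat [M] gives it as a motivation for his algorithm for homogenized coefficients, and notes that even its existence is unknown in two dimensions.

### Previous results

- Kesten [K82, Ch. 11] and Chayes and Chayes [CC] obtained upper and lower bounds with non-matching exponents.
- Gu, Hutchcroft and Li [GHL] proved $\sigma(p)\asymp(p-p_c)^3$ on $\mathbb Z^d$ for $d\ge11$.
- Exactly at $p=\frac12$, Đanković, Markering, Miller and Yuan [DMMY] proved that resistances and graph distances at scale $n$ are $n^{\zeta+o(1)}$ and $n^{\chi+o(1)}$, for some exponents $\zeta$ and $\chi$. Miller and Yuan [MY] showed $\frac34\le\zeta\le\frac43$.
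- Armstrong, Kuusi and Loher [AKL] proved that the homogenization length of a medium with finite range of dependence is at most an unspecified power of the contrast.

### New results

**Theorem 1.** *Let $t=\frac43\zeta$. As $p\downarrow\frac12$,*
$$\sigma(p)=(p-\tfrac12)^{t+o(1)}.$$
*Moreover $\zeta>\frac34$, so $1<t\le\frac{16}9$.*

The next law was predicted in [ES, S]. In particular it shows that the superconductivity exponent exists and equals $t$.

**Theorem 2.** *Let $\Delta=|p-\frac12|^t+\sqrt h$. As $\Delta\to0$,*
$$\sigma(p,h)=\Delta^{1+o(1)}\quad\text{for }p\ge\tfrac12,\qquad \sigma(p,h)=h\,\Delta^{-1+o(1)}\quad\text{for }p\le\tfrac12 .$$

The third result gives the sample size needed to compute the homogenized coefficient of the critical mixture. Embed the lattice regularly in the plane, and let $a(\cdot)=a_z$ on the hexagonal cell of $z$. At $p=\frac12$ this medium homogenizes to $\sqrt h\,I$. For a translate $Q$ of the rhombus $Q_R=\{|x|<R/2\}$, define the symmetric matrix $A(Q)$ by
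$$e\cdot A(Q)e=\min_{U\in e\cdot x+H^1_0(Q)}\frac1{|Q|}\int_Qa|\nabla U|^2 .$$

**Theorem 3.** *Let $p=\frac12$ and $\tau\in(0,1]$. As $h\downarrow0$,*
$$\inf\big\{R\ge1:\ \mathbb EA(Q_R)\le(1+\tau)\sqrt h\,I\big\}=h^{-\frac1{2\min(\zeta,1)}+o(1)}.$$

The physical prediction is $h^{-1/(2\zeta)}$; see [AK, (1.4)]. The minimum in Theorem 3 comes from the boundary layer. Simulations give $\zeta\approx0.983$ [G], in which case the two exponents agree.

**Theorem 4.** *For $p>\frac12$, let $\ell_N$ be the length of the shortest open left-right crossing of $\Lambda_N$. As $p\downarrow\frac12$, the almost sure lower and upper limits of $\ell_N/N$ as $N\to\infty$ are both $(p-\frac12)^{-\frac43(\chi-1)+o(1)}$.*

We do not compute $\zeta$ or $\chi$. Apart from classical results, we use two statements from the preprint [DMMY]. The upper bound in Theorem 3 also uses one from the preprint [AKL].

### Method

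The main task is to carry critical estimates up to the correlation length. Kesten [K87] did this for arm events using Russo's formula. A resistance differs from an arm event in that it is affected by sites that are pivotal only at small scales. We apply Russo's formula to the *worst distortion* $Y$ of the resistance metric, over all pairs of points and all scales. The effect of changing one site on the worst pair is controlled by $Y$ itself. This gives a closed differential inequality for the truncated moments of $Y$.

## 2. Inputs and conventions

Let $B(x,r)=\{y:|y-x|\le r\}$ and $\partial B(x,r)=\{y:|y-x|=r\}$. An edge is open if both its endpoints are open.

**Random paths.** We treat distance and resistance together. Let $(q,\beta)$ be $(1,\chi)$ or $(2,\zeta)$, so that $\frac34\le\beta\le2$. For a random path $\Gamma$ in a fixed configuration, put
$$\mu(e)=P(e\in\Gamma),\qquad \mu(x)=P(x\in\Gamma),\qquad \mathcal E(\Gamma)=\sum_e\mu(e)^q .$$
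Let $\mathcal E(\Gamma;U)$ be the same sum over edges inside $U$. Let $W(x,y)$ be the least energy $\mathcal E$ of a random open path from $x$ to $y$, or $\infty$ if there is none. Minimizers may be taken self-avoiding.

For $q=1$, $W$ is the graph distance. For $q=2$ it is the effective resistance, by Thomson's principle and the decomposition of the current into paths. In both cases $W$ satisfies the triangle inequality. The same definition applies to sets in place of $x,y$.

By Minkowski's inequality, $\mathcal E^{1/q}$ is subadditive under concatenation and convex under mixing. For $q=2$ and paths with at least one edge, $\sum_x\mu(x)^2\le12\,\mathcal E(\Gamma)$.

Write $\mathcal D(u;U)$ for the sum of $|\nabla u(e)|^2$ over open edges in $U$. If $q=2$ and $\Gamma$ is a random open path from $x$ to $y$ in $U$, then Cauchy–Schwarz gives
$$|u(x)-u(y)|^2\le\mathcal E(\Gamma)\,\mathcal D(u;U). \tag{2.1}$$

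**Critical inputs.** Put $S(x,r)=W(x,\partial B(x,r))$.

**(I1)** [DMMY, Cor. 1.3] Under the incipient infinite cluster measure, for all $\varepsilon,\alpha>0$,
$$\mathbb P_{\rm IIC}\big(S(0,r)\notin[r^{\beta-\varepsilon},r^{\beta+\varepsilon}]\big)=O(r^{-\alpha}).$$

**(I2)** [DMMY, Cor. 1.2] Let $T_n$ be the left-right resistance of $\Lambda_n$, and let $m_n=\mathbb E_{1/2}[T_n\mid T_n<\infty]$. Then $m_n=n^{\zeta+o(1)}$, and each fixed quantile of $T_n$ given $T_n<\infty$ is comparable to $m_n$.

We use (I1) in the form
$$\mathbb P_{1/2}\big(S(0,r)<\infty,\ S(0,r)\notin[r^{\beta-\varepsilon},r^{\beta+\varepsilon}]\big)=O(r^{-\alpha}). \tag{2.2}$$
To deduce this, fix a configuration in $B(0,r)$ that joins $0$ to some $z\in\partial B(0,r)$. Outside the ball, require a half-plane arm of radius $10r$ from a neighbour of $z$, an open circuit between radii $2r$ and $4r$, and a connection from radius $2r$ to radius $N$. By the Russo–Seymour–Welsh (RSW) and FKG inequalities, this has probability at least $r^{-C}\mathbb P_{1/2}(0\leftrightarrow\partial B(0,N))$. Letting $N\to\infty$ gives $\mathbb P_{1/2}(E)\le r^C\mathbb P_{\rm IIC}(E)$ for the event $E$ in (2.2).

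**Classical inputs** [K87, SW, N]. The correlation length is $L(p)=|p-\frac12|^{-4/3+o(1)}$. RSW estimates hold for both colours up to scale $L(p)$. For $p>\frac12$, an annulus with radii $R,2R$ contains an open circuit with probability tending to $1$ as $R/L(p)\to\infty$.

The alternating four-arm probability $\pi_p(r,R)$ is quasi-multiplicative and comparable to $\pi_{1/2}(r,R)$ for $R\le L(p)$. Also $\pi_{1/2}(1,R)=R^{-5/4+o(1)}$.

**Conventions.** Fix small $\eta,\kappa>0$ and put $K=n^\kappa$. The *window* is the set of $p$ with
$$|p-\tfrac12|\le n^{-3/4-\eta}.$$
In the window, $n\le L(p)$ for large $n$, and
$$\pi_p(r,R)\le n^{o(1)}(r/R)^{5/4}\qquad(1\le r\le R\le n). \tag{2.3}$$
An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-\alpha})$ for every $\alpha$, uniformly in the window. We write $X\preceq X'$ if $X\le K^CX'$ for large $n$, where $C$ is an absolute constant, independent of $\eta$ and $\kappa$. This notation absorbs constants and powers of $\log n$.

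## 3. Stability below the correlation length

We work on the torus $(\mathbb Z/n\mathbb Z)^2$. Let $d(x,y)$ be the least $D$ such that an open path in $B(x,D)$ joins $x$ to $y$. Taking maxima over distinct connected sites, put
$$Y^-=1\vee\max\frac{|x-y|^\beta}{W(x,y)},\qquad Y^+=1\vee\max\frac{W(x,y)}{d(x,y)^\beta},\qquad Y=Y^-\vee Y^+ .$$

**Theorem 5.** *For all $\eta,\kappa>0$, we have $Y\le K$ w.o.p.*

### 3.1. Cuts and pivotal sites

A *scale* is a power of two in $[2,n/10]$. For a site $v$, let $s(v)$ be the least scale $s$ with the following property: all open neighbours of $v$ that are joined to $\partial B(v,s)$ in $B(v,s)\setminus\{v\}$ are joined to each other in that set. Put $s(v)=\infty$ if there is no such scale. Note that $s(v)$ does not depend on the state of $v$.

**Lemma 6.** *The following hold w.o.p.*

**(C)** *For every $x$ and every integer $1\le r\le n/10$, some set $F(x,r)\subset\{y:r\le|y-x|\le2r\}$ of at most $K$ sites meets every open path from $B(x,r)$ to $\partial B(x,2r)$.*

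**(P)** *For every scale $s$, every ball of radius $s$ contains at most $Ks^{3/4}$ sites with $s(v)\ge s$.*

*Proof.* By Menger's theorem, the BK inequality and RSW, (C) fails at a given $(x,r)$ with probability at most $e^{-cK}$.

For (P) we use the usual spanning-tree moment bound. If $s(v)\ge s\ge4$, then $v$ has four alternating arms to distance $s/2$. Fix $m$ sites in the ball. For $0\le k\le\log_2s$, join two of them if they are within distance $2^k$, and let $N_k$ be the number of components.

Split the range of $k$ into at most $m$ intervals $[i,j]$ on which the components do not change. For each interval and each component, take the annulus with radii $2m2^i$ and $2^j/3$ around one site of the component. Discard empty annuli, at the cost of a constant depending on $m$. The remaining annuli are disjoint. By (2.3), the probability that all $m$ sites have four arms is at most
$$n^{o(1)}\prod_k2^{-5N_k/4}\le n^{o(1)}s^{-5/4}\prod_{e\in T}(1+|e|)^{-5/4}.$$
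Here $T$ is a minimal spanning tree of the sites, so that $N_k-1$ is the number of its edges longer than $2^k$.

Summing over labelled trees and positions bounds the $m$-th moment of the count by $n^{o(1)}s^{3m/4}$. Markov's inequality with large $m$ proves (P). ∎

Covering a ball by balls of radius $\lfloor\rho/5\rfloor$ gives the following consequence of (C), which is trivial for $\rho<5$.

**(C′)** Let $1\le\rho\le R$. Suppose a family of open paths, each of diameter at least $\rho$ and each meeting $B(x,R)$, has no site on more than two of its members. Then it has at most $CK(R/\rho)^2$ members.

### 3.2. The critical point

**Lemma 7.** *At $p=\frac12$, for every $\varepsilon>0$, we have $Y\le n^\varepsilon$ w.o.p.*

*Proof.* Since $\kappa$ is arbitrary, it suffices to show $Y\preceq1$.

We have $W(x,y)\ge S(x,\lfloor|x-y|/5\rfloor)$. Using (2.2) when $|x-y|\ge K$, and $W\ge\frac16$ otherwise, gives $Y^-\preceq1$.

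Now fix $\alpha$. There is a constant $k$ such that, with probability $1-O(n^{-\alpha})$, the following hold for all $x$ and all $K^2\le r\le n/10$.

1. Some set of at most $k$ sites in $\{y:r/K\le|y-x|\le r\}$ meets all open paths from $x$ to $\partial B(x,r)$.
2. After closing any set of at most $k$ sites, $S(x,r)$ is either infinite or at most $Kr^\beta$.

Indeed, by Menger, BK and RSW, the first statement fails at a given $(x,r)$ with probability at most $K^{-ck}$. The second follows from (2.2). There are $O(n^{2k})$ sets to consider, and closing a given set multiplies probabilities by at most $2^k$.

Choose a set $F$ as in statement 1 that is minimal for inclusion, and let $z\in F$. After closing $F\setminus\{z\}$, the site $x$ is still joined to $\partial B(x,r)$, and every joining path visits $z$. Statement 2 therefore gives
$$W(x,z)\le Kr^\beta\qquad\text{for all }z\in F. \tag{3.1}$$

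For $R\le n$, let $w(R)$ be the largest $W(x,y)$ over pairs joined by an open path of diameter at most $R$. If $R\le20K^2$, then $w(R)\le(2R+1)^2\preceq1$.

Otherwise take such a path, self-avoiding, and put $r=\lfloor R/10\rfloor$ and $x_0=x$. As long as the part of the path after $x_i$ reaches $\partial B(x_i,r)$, (3.1) provides a later site $x_{i+1}$ on it with
$$|x_{i+1}-x_i|\ge r/K,\qquad W(x_i,x_{i+1})\le Kr^\beta.$$
By (C′), this stops after at most $CK^3$ steps. The remaining part has diameter at most $R/5$. Thus $w(R)\le CK^4R^\beta+w(R/5)$. Iterating gives $w(R)\preceq R^\beta$, and hence $Y^+\preceq1$. ∎

### 3.3. Changing one site

Write $\omega^v$ and $\omega_v$ for $\omega$ with $v$ opened and closed, respectively.

**Lemma 8.** *Suppose that $\omega$ satisfies (C) and $Y^-(\omega)\le K$, and that $n$ is large.*

*(a) If $r\ge1$ and $W(x,y)\le K^3r^\beta$, then some random open path from $x$ to $y$ inside $B(x,K^{10}r)$ has energy at most $4W(x,y)$.*

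*(b) Let $v$ be closed and let $s$ be a scale. If $\Gamma$ is a random self-avoiding path, open in $\omega^v$, with endpoints outside $B(v,2s)$, then $\mu(v)^qs^\beta\preceq\mathcal E(\Gamma;B(v,2s))$.*

*Proof.* (a) Let $R=\lceil K^9r\rceil$. If $R>n/10$, the stated ball is the whole torus. Otherwise let $\Gamma$ be optimal, and let $z\in F(x,R)$ have $\mu(z)>0$. Conditioning $\Gamma$ to visit $z$ and stopping it there shows that $\mu(z)^qW(x,z)\le W(x,y)$. Hence $\mu(z)^q\le K^{4-9\beta}\le K^{-11/4}$.

So $\Gamma$ meets $F(x,R)$ with probability at most $K^{-3/8}\le\frac12$. Condition it to avoid this set.

(b) After visiting $v$, the path runs in $\omega$, inside $B(v,2s)$, from a neighbour $b$ of $v$ to some $z\in F(v,s)$. Some pair $(b,z)$ occurs with probability at least $\mu(v)/(6K)$. Since $W(b,z)\ge(s/2)^\beta/K$, the claim follows. ∎

Given two sites $x,y$, call $v$ *exceptional* if $s(v)=\infty$ or if $v$ is within distance $2s(v)$ of $x$ or $y$. Under (P), the number of exceptional sites is $\preceq n^{3/4}$.

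Suppose $v$ is not exceptional, and an open self-avoiding path from $x$ to $y$ passes through $b,v,b'$ consecutively. By the definition of $s(v)$,
$$b\text{ and }b'\text{ are joined by an open path in }B(v,s(v))\setminus\{v\}. \tag{3.2}$$
Put $U_v=B(v,K^{11}s(v))$. Summing (P) over scales gives, for every edge $e$,
$$\#\{v\text{ not exceptional}:e\subset U_v\}\preceq n^{3/4}. \tag{3.3}$$

**Lemma 9 (closing).** *Let $Z=Y\wedge K$. If $\omega$ satisfies (C) and (P), then*
$$\sum_{v\text{ open}}\Big(1-\frac{Z(\omega_v)}{Z(\omega)}\Big)_+\preceq n^{3/4}.$$

*Proof.* We may assume $Y(\omega)>1$. Let $(x,y)$ attain $Y(\omega)$. Each exceptional site contributes at most one, so we discard these sites.

If $v$ contributes a positive term, then $Y(\omega_v)<K$, and the term is at most $1-Y(\omega_v)/Y(\omega)$. Write $s=s(v)$.

*Case 1: $Y(\omega)=W(x,y)/D^\beta$, where $D=d(x,y)$.* Closing $v$ does not decrease $W(x,y)$. By (3.2), it keeps $x$ and $y$ connected and increases $d(x,y)$ by at most $s$. It leaves $d(x,y)$ unchanged unless $D-s<|v-x|\le D$. In that case $s\le D$, and the term is at most $\beta s/D$.

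This shell is covered by $CD/s$ balls of radius $s$. By (P), the sum is at most $C\sum_sKs^{3/4}\preceq n^{3/4}$.

*Case 2: $Y(\omega)=|x-y|^\beta/W$, where $W=W(x,y)$.* Let $\Gamma$ be optimal in $\omega$, and let $W'$ be the value of $W(x,y)$ in $\omega_v$. Lemma 8 applies to $\omega_v$.

For $b,b'$ as in (3.2), the bound $Y(\omega_v)<K$ and Lemma 8(a) give a random detour from $b$ to $b'$. It is open in $\omega_v$, lies in $U_v$, and has energy $\preceq s^\beta$. Insert this detour whenever $\Gamma$ visits $v$. Using Lemma 8(b),
$$W'-W\preceq\mathcal E(\Gamma;U_v)+\mu(v)^qs^\beta\preceq\mathcal E(\Gamma;U_v).$$
The term of $v$ is at most $(W'-W)/W$. Sum over $v$, using (3.3) and $\mathcal E(\Gamma)=W$. ∎

**Lemma 10 (opening).** *Let $q=2$ and $Z^+=Y^+\wedge K$. Suppose that $\omega$ satisfies (P), and that $\omega$ and every $\omega^v$ satisfy (C) and $Y^-\le K$. Then*
$$\sum_{v\text{ closed}}\Big(1-\frac{Z^+(\omega^v)}{Z^+(\omega)}\Big)_+\preceq n^{3/4}.$$

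*Proof.* We may assume $Y^+(\omega)>1$. Let $(x,y)$ attain it, and put $W=W(x,y)$ and $D=d(x,y)$. Consider a non-exceptional $v$ with a positive term. Let $s=s(v)$, and let $\Gamma$ be optimal from $x$ to $y$ in $\omega^v$, with energy $W'$.

We have $Y^+(\omega^v)<K$, and opening $v$ does not increase $d(x,y)$. Hence $W'\le KD^\beta$, and the term is at most $1-W'/W$.

*Case 1: $Y^+(\omega)\le K^2$.* Let $u$ be the potential in $\omega$ with $u(x)=0$, $u(y)=1$ and $\mathcal D(u)=1/W$. For $b,b'$ as in (3.2), Lemma 8(a) and (2.1) give
$$|u(b)-u(b')|^2\preceq s^\beta\mathcal D(u;U_v).$$
Sum the increments of $u$ along $\Gamma$ and take expectations. With $E_v=\mathcal E(\Gamma;U_v)$, Cauchy–Schwarz and Lemma 8(b) give
$$1\le(W'-E_v)^{1/2}\mathcal D(u)^{1/2}+K^CE_v^{1/2}\mathcal D(u;U_v)^{1/2}\le\big[W'\big(\mathcal D(u)+K^{2C}\mathcal D(u;U_v)\big)\big]^{1/2}.$$
Thus $1-W'/W\le W/W'-1\preceq\mathcal D(u;U_v)/\mathcal D(u)$. Sum over $v$ using (3.3).

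*Case 2: $Y^+(\omega)>K^2$.* Now $4W'<W$. So the random path given by Lemma 8(a) in $\omega^v$ must use $v$, and $v\in B(x,K^{10}D)$.

Replace each passage $b,v,b'$ of $\Gamma$ by an optimal random path from $b$ to $b'$ in $\omega$. This gives
$$W^{1/2}\le W'^{1/2}+\big(Y^+(\omega)(2s)^\beta\big)^{1/2},$$
so $1\le K^{-1/2}+(2s/D)^{\beta/2}$. For large $n$ this forces $s\ge D/4$. By (P), the number of sites in $B(x,K^{10}D)$ with $s(v)\ge D/4$ is $\preceq n^{3/4}$. ∎

### 3.4. Proof of Theorem 5

For $q=1$, Theorem 5 is claimed and used only in the half $p\ge\frac12$ of the window. For $q=2$ we prove it in the whole window.

It suffices to treat $\kappa$ small in terms of $\eta$. Fix an integer $m$ and put $f(p)=\mathbb E_pZ^m$. For $p\ge\frac12$ in the window, use Russo's formula, the inequality $1-x^m\le m(1-x)_+$, and Lemmas 6 and 9:
$$f'(p)=\frac1p\,\mathbb E_p\sum_{v\text{ open}}\big(Z(\omega)^m-Z(\omega_v)^m\big)\le2mK^Cn^{3/4}f(p)+1 .$$
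The last term bounds $2n^2K^m$ times the probability that (C) or (P) fails.

Take $C\kappa<\eta$. Gronwall's lemma and Lemma 7 give $f(p)\le2(f(\frac12)+1)\le n$ for large $n$. Hence $\mathbb P_p(Y\ge K)\le n^{1-\kappa m}$, and $m$ is arbitrary.

Now let $q=2$ and $p\le\frac12$. Since $Y^-$ is increasing in $\omega$, Lemma 7 gives $Y^-\le K$ w.o.p. Opening a given site changes probabilities by a bounded factor, so the hypotheses of Lemma 10 hold w.o.p. The same argument, applied to $-\frac d{dp}\mathbb E_p(Z^+)^m$, gives $Y^+\le K$ w.o.p. ∎

We now return to the plane. In the next statement, "colour" means open or closed if $q=2$. If $q=1$, it means open, and $p\ge\frac12$.

**Corollary 11.** *W.o.p., the following hold for each colour, all $x\in B(0,n^2)$ and all integers $1\le r\le n$.*

**(R1)** *There is a cut set $F(x,r)$ as in (C).*

**(R2)** *Every random path of that colour from $x$ to a site $y$, contained in $B(x,n)$, has energy at least $|x-y|^\beta/K$.*

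**(R3)** *If a path of that colour with diameter at most $r$ joins $x$ to $y$, then so does a random path of that colour in $B(x,Kr)$ with energy at most $Kr^\beta$.*

*Proof.* We may assume $\kappa<\eta/10$. Apply Lemma 6, Theorem 5 and Lemma 8(a) on the torus of side $\lceil n^{1+\eta/2}\rceil$, with parameters $\eta/4$ and $\kappa/30$. The ball $B(x,2Kn)$ embeds in this torus. Take a union bound over $x$. For closed paths, replace $p$ by $1-p$. ∎

Cut a self-avoiding path into pieces of diameter $\rho$, count them by (C′), and apply (R3) to each. This gives:

**(R4)** Let $\rho\le\min(n,R)$ be a positive integer. An open path of diameter at most $R$ in $B(0,n^2/2)$ can be replaced by a random open path with the same endpoints, lying within distance $K\rho$ of it, with energy at most $CK^3(R/\rho)^4\rho^\beta$.

## 4. Cutoff functions for the mixture

In this section $q=2$. Let $\operatorname{cap}(z,r)$ be the minimum of $\sum_ea_e|\nabla\varphi(e)|^2$ over functions $\varphi$ with values in $[0,1]$ that equal $1$ on $B(z,r)$ and vanish outside $B(z,5r)$. Let $\varphi_{z,r}$ be a minimizer, chosen by a local, translation-covariant rule. A piecewise linear cutoff shows that $\operatorname{cap}(z,r)\le C$ always.

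**Proposition 12.** *On the event of Corollary 11, for all $z\in B(0,n)$, $1\le r\le n/10$ and $h\in[0,1]$,*
$$\operatorname{cap}(z,r)\preceq r^{-\zeta}+hr^\zeta .$$

*Proof.* We may take $z=0$ and $r>K^3$. Let $Q=[2r,3r]\times[-4r,4r]$. We will construct a random lattice path from the bottom to the top of $Q$, within distance $r/K$ of $Q$, whose visiting probabilities $\mu'$ satisfy
$$\sum_{x\text{ open}}\mu'(x)^2\preceq r^{-\zeta},\qquad\sum_{x\text{ closed}}\mu'(x)^2\preceq r^{\zeta}. \tag{4.1}$$

This suffices. Take four such paths, one on each side of $B(0,r)$. Let $\varphi(x)$ be the probability that $x$ lies on their union or is separated from infinity by it. Then $\varphi$ is admissible. For neighbours $x,y$, the difference $|\varphi(x)-\varphi(y)|$ is at most the probability that $x$ or $y$ lies on the union. So (4.1) gives the proposition.

*Step 1: a path that rarely visits any given open site.* By (R1), there are two sets of at most $CK$ sites, within distance $r/5$ of the left and right sides of $Q$ respectively, that each meet all open left-right crossings. Any random open crossing visits some pair of sites, one from each set, with probability at least $(CK)^{-2}$. By (R2), its energy is at least $K^{-C}r^\zeta$.

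By Dirichlet's principle, there is therefore a function $u:Q\to[0,1]$, equal to $0$ on the left side and $1$ on the right side, with $\mathcal D(u;Q)\preceq r^{-\zeta}$.

Let $\vartheta$ be uniform in $(0,1)$. Consider the closed sites of $Q$, together with the open sites $x$ that have an open neighbour $y\in Q$ with $u(x)\le\vartheta<u(y)$. This set meets every left-right lattice crossing. By planar duality it contains a bottom-top crossing $\Gamma$, and
$$\sum_{x\text{ open}}\mu(x)^2\le2\mathcal D(u;Q)\preceq r^{-\zeta}. \tag{4.2}$$

*Step 2: small closed clusters are rarely visited.* Put $\rho=r/K^2$. The *size* of a closed cluster is its diameter plus one, and a cluster is *small* if its size is at most $\rho$. Let $\mathcal C$ be a small cluster of size $s$ that meets $Q$, and fix $c\in\mathcal C$. We claim that
$$P(\Gamma\cap\mathcal C\ne\emptyset)^2\preceq s^\zeta\sum_{x\in B(c,2s)\text{ open}}\mu(x)^2. \tag{4.3}$$

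The outer boundary of $\mathcal C$ contains an open circuit around $\mathcal C$ in $B(c,s)$. Cut it into arcs as follows. From the current site $x_i$, run until reaching distance $l_i=\lfloor|x_i-c|/(10K)\rfloor$ from $x_i$, or until the circuit is complete. If $l_i=0$, take a single edge. Applying (C′) to each dyadic range of $|x_i-c|$ shows that the number of arcs is $\preceq1$.

Replace each arc with $l_i\ge1$ using (R3). The arc and its replacement both lie in the convex set $B(x_i,2Kl_i)$, which does not contain $c$. We obtain a random open loop in $B(c,2s)$, of energy $\preceq s^\zeta$, with winding number $\pm1$ about $c$. Since the loop avoids $\mathcal C$, it has this winding number about every site of $\mathcal C$.

Hence $\Gamma$ meets the loop whenever it visits $\mathcal C$. Take the loop independent of $\Gamma$, with visiting probabilities $\nu$. Then $P(\Gamma\cap\mathcal C\ne\emptyset)\le\sum_x\mu(x)\nu(x)$, and Cauchy–Schwarz gives (4.3).

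*Step 3: rerouting inside closed clusters.* We partition the closed sites of $Q$ into *pieces*. The sites of each small cluster form one piece.

For the other sites, put $\rho'=\lfloor\rho/5\rfloor$ and cover $Q$ by $\preceq1$ balls $B(z',\rho')$. A closed site in such a ball whose cluster is not small is joined, by a closed path in $B(z',2\rho')$, to a site of the closed cut set $F(z',\rho')$. Assign to it one such ball and cut site, and group the sites accordingly. This gives $\preceq1$ further pieces. In each of them, any two sites are joined by a closed path of diameter at most $\rho$.

Now follow $\Gamma$. On entering a piece, go to the last site of $\Gamma$ in that piece by a random closed path from (R3), and then continue along $\Gamma$. Each piece is used at most once. The new path stays within distance $K\rho=r/K$ of $Q$. It visits no new open site, so (4.2) gives the first bound in (4.1).

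The pieces from clusters that are not small contribute $\preceq r^\zeta$ to the second sum. A small cluster $\mathcal C$ of size $s$ contributes
$$\sum_{x\in\mathcal C}\mu'(x)^2\preceq s^\zeta P(\Gamma\cap\mathcal C\ne\emptyset)^2\preceq s^{2\zeta}\sum_{x\in B(c,2s)\text{ open}}\mu(x)^2 .$$
By (C′) for closed paths, applied to each dyadic range of sizes, each site lies in $\preceq1$ of the balls $B(c,2s)$. By (4.2), the total is $\preceq r^{2\zeta}r^{-\zeta}$. ∎

## 5. The near-critical exponents

### 5.1. Upper bound on the conductivity

Put
$$u=\frac{\sum_{z\in r\mathbb Z^2}z_1\varphi_{z,r}}{\sum_{z\in r\mathbb Z^2}\varphi_{z,r}} .$$
The denominator is at least one and the supports have bounded overlap. Hence
$$|\nabla u(e)|^2\le Cr^2\sum_z|\nabla\varphi_{z,r}(e)|^2.$$
Averaging this construction over the $r^2$ translates of the grid gives a function of the form $x_1+f(\theta_x\omega)$ with $f$ local. By convexity, $\sigma(p,h)\le C\,\mathbb E_p\operatorname{cap}(0,r)$.

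Choose $r=\lfloor\Delta^{-(1-2\eta)/\zeta}\rfloor$ and $n=10r$. Since $|p-\frac12|\le\Delta^{3/(4\zeta)}$, the parameter $p$ is in the window when $\Delta$ is small. Since $h\le\Delta^2$, Proposition 12 gives $\sigma(p,h)\preceq\Delta^{1-2\eta}$. As $\kappa$ and $\eta$ are arbitrary,
$$\sigma(p,h)\le\Delta^{1-o(1)}. \tag{5.1}$$

### 5.2. Lower bound on the conductivity

Let $\delta=p-\frac12>0$ be small, and put
$$n=\lfloor\delta^{-1/(3/4+\eta)}\rfloor,\qquad K=n^\eta,\qquad R=\lceil n^{1+2\eta}\rceil .$$
Then $p$ is in the window, and $R/L(p)\to\infty$ as $\delta\to0$.

Call $z\in\mathbb Z^2$ *good* if the annulus with radii $R,2R$ around $Rz$ contains an open circuit, and (R1) and (R3) hold at all sites of $B(Rz,4R)$. Choose a site $x_z$ on the circuit.

The circuits of good nearest neighbours $z,z'$ intersect. The proof of (R4), with $\rho=n$, then gives a random open path from $x_z$ to $x_{z'}$ in $B(Rz,4R)$ with
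$$\mathcal E\le Cn^{\beta+11\eta}. \tag{5.2}$$

Goodness has a bounded range of dependence, and its probability tends to one. By [LSS], the good sites dominate Bernoulli percolation of density close to one. By Menger's theorem and Peierls' bound, almost surely for all large $N$, the square $[0,N]^2$ contains $cN$ disjoint good left-right crossings. At least half of them have length at most $CN$. The same holds for rectangles of bounded aspect ratio.

Let $u(x)=x_1+f(\theta_x\omega)$ with $f$ local. For large $N$, along each of these short crossings the increments $u(x_{z'})-u(x_z)$ sum to at least $NR/2$. Their squares therefore sum to at least $cNR^2$.

Sum over the crossings and use (2.1) and (5.2). The Dirichlet energy of $u$ in a box of side $CNR$ is at least $cN^2R^2n^{-\zeta-11\eta}$. Taking expectations gives $\sigma(p)\ge cn^{-\zeta-11\eta}$. As $\eta$ is arbitrary,
$$\sigma(p)\ge\delta^{t+o(1)}. \tag{5.3}$$
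Together with (5.1) at $h=0$, this proves the power law in Theorem 1.

### 5.3. Proof of Theorem 2

We first compare the network with the hexagonal medium, with constants independent of $h$.

Given a function $U$ on the plane, let $u(x)$ be its mean on the cell of $x$. Poincaré's inequality on two adjacent cells bounds $a_{xy}(u(x)-u(y))^2$ by $C\int a|\nabla U|^2$ over those cells.

Conversely, given $u$, let $U$ be piecewise affine on the barycentric subdivision of the tiling. At each vertex of the subdivision, give $U$ the value $u(y)$, where $y$ maximizes $a_y$ among the cells containing that vertex, with ties broken by a fixed translation-invariant order. The energy of $U$ in the cell of $x$ involves only neighbours with $a_y\ge a_x$. It is therefore at most $C\sum_{y\sim x}a_{xy}(u(x)-u(y))^2$.

Both maps are local and translation covariant. Hence $\sigma(p,h)\asymp\sigma_{\rm hex}(p,h)$, the homogenized coefficient of the hexagonal medium, which is scalar by symmetry. For $h>0$, Keller–Dykhne duality [JKO] states that $\sigma_{\rm hex}(p,h)\,\sigma_{\rm hex}(1-p,h)=h$. So
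$$\sigma(p,h)\,\sigma(1-p,h)\asymp h. \tag{5.4}$$

For $p\ge\frac12$, monotonicity, (5.3) and (5.4) give
$$\sigma(p,h)\ge\max\big(\sigma(p,0),\sigma(\tfrac12,h)\big)\ge\Delta^{1+o(1)},$$
which matches (5.1). The case $p\le\frac12$ follows from (5.4) if $h>0$. If $h=0$, both sides vanish. ∎

### 5.4. Proof of Theorem 4

Take $q=1$, with $n,K,R$ as in Section 5.2.

For the upper bound, take a good crossing with at most $CN/R$ blocks that runs through the middle third of $\Lambda_N$ and extends beyond both sides. By (5.2), $\ell_N\le CNn^{\chi-1+9\eta}$ for large $N$.

For the lower bound, tile the plane by cells of side $n$. Call a cell *regular* if (R2) holds at all its sites. This property has a bounded range of dependence and probability tending to one. By [LSS] and Peierls' bound, almost surely for large $N$, every crossing of $\Lambda_N$ meets at least $cN/n$ regular cells.

An open crossing has at least $n^\chi/K$ edges within distance $n$ of each regular cell it meets. These neighbourhoods have bounded overlap, so $\ell_N\ge cNn^{\chi-1-\eta}$. As $\eta$ is arbitrary, the theorem follows. ∎

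## 6. Proof that $\zeta>3/4$

We follow the links-and-blobs picture of Coniglio [Co]. Pairs of parallel strands contribute resistance at every scale, and we show that these contributions are disjoint.

Let $p=\frac12$ and $\pi=\pi_{1/2}$. Let $s,n$ be powers of $16$ with $s_0\le s\le n/16^3$, where $s_0$ is a large constant. Let $z\in100s\mathbb Z^2$ be within distance $n/8$ of the centre of $\Lambda_n$. Let $Q_1$ and $Q_2$ be the translates of $\Lambda_s$ centred at $z+(0,s)$ and $z-(0,s)$. Let $H(z,s)$ be the following event.

1. Each $Q_i$ has a closed left-right crossing in its top fifth and in its bottom fifth. Closed paths in $\Lambda_n$ join the highest of these four crossings to the top of $\Lambda_n$, the lowest to the bottom, and the middle two to each other.
2. For each $i$, some open left-right crossing of $\Lambda_n$ stays at distance at least $s/2$ from $Q_i$.
3. There are four alternating arms from $\partial B(z,4s)$ to $\partial B(z,n/4)$.

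By Kesten's arm separation theorem, RSW and the generalized FKG inequality [K87, N], we have $\mathbb P(H(z,s))\ge c\,\pi(s,n)$. To see this, take well-separated arms from $B(z,4s)$: closed ones to the top and bottom of $\Lambda_n$, and open ones to the left and right. Inside $B(z,4s)$, build the closed paths of condition 1. Also build an open circuit through the middle fifths of both $Q_i$, whose vertical parts are at horizontal distance between $2s$ and $3s$ from $z$, and attach it to the two open arms. This uses boundedly many corridors of width comparable to $s$, and corridors of opposite colours are disjoint.

Let $H'(z,s)$ be the event that, in addition, both $Q_i$ have left-right resistance at least $c_1m_s$. By (I2), this extra condition fails with arbitrarily small probability if $c_1$ is small. It is independent of condition 3. So for a suitable $c_1>0$,
$$\mathbb P(H'(z,s))\ge c\,\pi(s,n).$$

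On $H(z,s)$, the sites of any open left-right crossing of $\Lambda_n$ contain a left-right crossing of $Q_1$ or of $Q_2$. Otherwise each $Q_i$ would have a bottom-top crossing avoiding those sites. With the paths of condition 1, these would form a bottom-top crossing of $\Lambda_n$ disjoint from the left-right one.

This has two consequences. First, on $H'(z,s)$, the optimal random crossing of $\Lambda_n$ contains a crossing of one of the $Q_i$ with probability at least $\frac12$. Hence
$$\sum_{x\in Q_1\cup Q_2}\mu(x)^2\ge cm_s.$$

Second, the sets $Q_1\cup Q_2$ for distinct pairs $(z,s)$ at which $H$ occurs are disjoint. This is clear when the values of $s$ agree. If $s'\le s/16$ and the set for $(z',s')$ met $Q_i$, then the crossing in condition 2 would avoid that whole set, which is impossible.

Since $T_n\ge\frac1{12}\sum_x\mu(x)^2$, summing and taking expectations gives
$$m_n\ge c\sum_s(n/s)^2\pi(s,n)\,m_s .$$
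Put $b_k=m_n/(n^2\pi(1,n))$ for $n=16^k$. Quasi-multiplicativity gives $b_k\ge c\sum_{j=k_0}^{k-3}b_j$, so $b_k$ grows exponentially in $k$. But $b_k=16^{k(\zeta-3/4+o(1))}$. Hence $\zeta>\frac34$, which completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

Let $p=\frac12$ and $\zeta_*=\min(\zeta,1)$.

### Lower bound

First take $e$ parallel to one side of $Q_R$. Place $cR$ disjoint half-discs of radius $\frac1{10}$ along that side. Each has $a\equiv1$ with probability at least $c$, and then carries energy at least $c$ by the trace inequality. So $|\mathbb EA(Q_R)|\ge c/R$.

Next take $e$ normal to the left and right sides. Extend the minimizer by constants beyond those sides, and pass to cell averages as in Section 5.3. Let $R$ be large and $n=\lceil4R\rceil$. By RSW and (R4) with $\rho=\lfloor R/K^2\rfloor$, with probability at least $c$ there is a random open path of energy $\preceq R^\zeta$ that joins the two constant regions within $\{|x_2|\le R/3\}$. By (2.1), $|\mathbb EA(Q_R)|\ge R^{-\zeta-o(1)}$.

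Thus $\mathbb EA(Q_R)\le2\sqrt h\,I$ forces $R\ge h^{-1/(2\zeta_*)+o(1)}$.

### Upper bound

Let $A'(Q)$ be the inverse Neumann matrix. That is, $e\cdot A'(Q)e$ is the least mean of $j\cdot a^{-1}j$ over divergence-free fields $j$ on $Q$ with the same normal trace as $e$. Both $A$ and $A'$ are subadditive, and $(\mathbb EA'(Q_R))^{-1}\le\sqrt h\,I$ for integer $R$.

Writing $j$ as a rotated gradient shows that $hA'(Q)$ is a rotation of the matrix $A(Q)$ for the medium $h/a$. This medium has the same law as $a$.

We use the following special case of [AKL, Theorem A]. Write $\square_m=(-3^m/2,3^m/2)^2$.

**(I3)** Consider a symmetric, uniformly elliptic, $\mathbb Z^2$-stationary field with unit range of dependence. Let $\gamma\in[0,1)$, $H>1$ and $\lambda,\lambda'>0$. Suppose a random variable $\mathcal S$ satisfies
$$\mathbb P(\mathcal S>x)\le\exp\Big(-\frac{\log^2x}{2\log H}\Big)\qquad(x\ge1). \tag{7.1}$$
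Suppose also that whenever $3^m\ge\mathcal S$, for all integers $k\le m$ and all $y\in3^k\mathbb Z^2\cap\square_m$,
$$|A(y+\square_k)|\le3^{\gamma(m-k)}\lambda,\qquad|A'(y+\square_k)|\le3^{\gamma(m-k)}\lambda'. \tag{7.2}$$
Then $\mathbb EA(\square_m)\le(1+\tau)(\mathbb EA'(\square_m))^{-1}$ once $3^m\ge3(2+H\lambda\lambda')^{C(\tau,\gamma)}$.

In the notation of [AKL], the tail (7.1) has growth constant $K_{\Psi_{\mathcal S}}=H$.

Fix $0<\gamma<\zeta_*$ and $\varepsilon>0$, and put
$$\xi=h^{-1/(2\zeta)},\qquad R_0=\lceil h^{-1/(2\gamma)}\rceil,\qquad H=h^{-\varepsilon},\qquad n=10R_0 .$$

*Step 1.* We show that w.o.p. every rhombus $Q\subset Q_{R_0}$ of side $s\ge1$ satisfies
$$|A(Q)|\preceq s^{-\zeta_*}+\sqrt h. \tag{7.3}$$

Let $D(x)$ be the distance from a site $x$ to the complement of $Q$. If $D(x)\ge100$, let $r$ be the largest power of two not exceeding $\min(D(x)/100,\xi)$, and let $z$ be a nearest point of $r\mathbb Z^2$ to $x$. Take the distinct cutoffs $\varphi_{z,r}$ obtained in this way. Add the indicator function of each site $z$ with $D(z)<100$.

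The sum of these functions is at least one. The balls $B(z,6r)$ have bounded overlap, and overlapping balls have comparable radii. As in Section 5.1, set $u=\sum(e\cdot z)\varphi\big/\sum\varphi$. This function equals $e\cdot x$ near $\partial Q$. Interpolate it as in Section 5.3, and restore the exact boundary values in a layer of unit width, at a cost of $Cs$.

For each $r\le\xi/2$ there are at most $Cs/r$ cutoffs. There are at most $C(s/\xi)^2$ cutoffs with $r>\xi/2$. Since $hr^\zeta\le r^{-\zeta}$ for $r\le\xi$, Proposition 12 gives
$$s^2|A(Q)|\preceq s+\sum_{r\le s\text{ dyadic}}sr^{1-\zeta}+s^2\xi^{-\zeta},$$
which implies (7.3).

*Step 2.* Tile the plane by translates of $Q_{R_0}$. Call a tile *good* if every rhombus $Q$ in it, of any side $s$, satisfies
$$\max\big(|A(Q)|,\,h|A'(Q)|\big)\le H(R_0/s)^\gamma\sqrt h .$$
The left side is always at most $1$, and $(R_0/s)^\gamma\sqrt h\ge\max(s^{-\gamma},\sqrt h)$. So (7.3) with $\kappa$ small, together with duality, shows that a tile is good w.o.p.

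Pass to lattice coordinates and rescale so that the tiles are unit squares. The field is now $\mathbb Z^2$-stationary with unit range of dependence. Matrix norms change only by constant factors. Put $\lambda=CH\sqrt h$ and $\lambda'=CH/\sqrt h$, with $C$ large.

By subadditivity, (7.2) holds at level $m\ge0$ if all tiles in $\square_m$ are good. So w.o.p. it holds for all $m$ with $1\le3^m\le R_0^3$.

Now suppose $3^m>R_0^3$. If $3^{m-k}\ge R_0$, then (7.2) follows from $h\le a\le1$. There are at most $CR_0^2$ other squares to check, each containing at least $3^{2m}/R_0^2$ tiles. By subadditivity, it suffices that the fraction of bad tiles in each is at most $\sqrt h$.

The tiles split into four families, each consisting of independent tiles. Each tile is bad with probability at most $h$, and $\sqrt h\ge1/R_0$. The binomial tail bound shows that (7.2) fails at level $m$ with probability at most $CR_0^2e^{-3^m/4}$.

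*Step 3.* Let $\mathcal S$ be the least $3^m\ge1$ such that (7.2) holds at all levels from $m$ on. By Step 2, $\mathbb P(\mathcal S>1)=O(h^\alpha)$ for every $\alpha$, and $\mathbb P(\mathcal S>x)\le e^{-cx}$ for $x\ge R_0^4$. For $1\le x\le R_0^4$, the right side of (7.1) is at least $h^{C(\gamma)/\varepsilon}$. So (7.1) holds for small $h$.

By (I3), $\mathbb EA(Q_R)\le(1+\tau)\sqrt h\,I$ for some $R\le R_0(CH^3)^{C(\tau,\gamma)}$. Letting $\varepsilon\downarrow0$ and then $\gamma\uparrow\zeta_*$ completes the proof. ∎

## References

[AK] S. Armstrong, T. Kuusi, *A coarse-graining theory for elliptic operators and homogenization in high contrast*, arXiv:2509.24887.

[AKL] S. Armstrong, T. Kuusi, A. Loher, *Homogenization at a polynomial scale in high contrast*, arXiv:2609.27647.

[CC] J. T. Chayes, L. Chayes, *Bulk transport properties and exponent inequalities for random resistor and flow networks*, Comm. Math. Phys. 105 (1986).

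[Co] A. Coniglio, *Cluster structure near the percolation threshold*, J. Phys. A 15 (1982).

[DMMY] I. Đanković, M. Markering, J. Miller, Y. Yuan, *The scaling limit of random walk and the intrinsic metric on planar critical percolation*, arXiv:2604.14122.

[ES] A. L. Efros, B. I. Shklovskii, *Critical behaviour of conductivity and dielectric constant near the metal–non-metal transition threshold*, Phys. Status Solidi B 76 (1976).

[G] P. Grassberger, *Conductivity exponent and backbone dimension in 2-d percolation*, Physica A 262 (1999).

[GHL] C. Gu, T. Hutchcroft, X. Li, *Diffusivity and metric exponents for slightly supercritical percolation in high dimensions*, arXiv:2611.30115.

[JKO] V. V. Jikov, S. M. Kozlov, O. A. Oleinik, *Homogenization of Differential Operators and Integral Functionals*, Springer, 1994.

[K82] H. Kesten, *Percolation Theory for Mathematicians*, Birkhäuser, 1982.

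[K87] H. Kesten, *Scaling relations for 2D-percolation*, Comm. Math. Phys. 109 (1987).

[Ki] S. Kirkpatrick, *Percolation and conduction*, Rev. Mod. Phys. 45 (1973).

[LSS] T. Liggett, R. Schonmann, A. Stacey, *Domination by product measures*, Ann. Probab. 25 (1997).

[LT] B. J. Last, D. J. Thouless, *Percolation theory and electrical conductivity*, Phys. Rev. Lett. 27 (1971).

[M] J.-C. Mourrat, *Efficient methods for the estimation of homogenized coefficients*, arXiv:1609.06674.

[MY] J. Miller, Y. Yuan, *Existence and uniqueness of the canonical Brownian motion in non-simple conformal loop ensemble gaskets*, arXiv:2512.04807.

[N] P. Nolin, *Near-critical percolation in two dimensions*, Electron. J. Probab. 13 (2008).

[S] J. P. Straley, *Critical phenomena in resistor networks*, J. Phys. C 9 (1976).

[SW] S. Smirnov, W. Werner, *Critical exponents for two-dimensional percolation*, Math. Res. Lett. 8 (2001).
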